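\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\parskip=\smallskipamount

\newcommand{\iii}{{\mathrm i}}
\newcommand{\vs}{{\mathfrak a}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\K}{{\mathbf K}}
\newcommand{\TT}{{\mathbf T}}
\newcommand{\AF}{{\mathcal A}}
\newcommand{\pars}{{\mathcal P}}
\newcommand{\Sg}{{\mathfrak S}}
\newcommand{\bs}{\backslash}
\newcommand{\cu}{\operatorname{cus}}
\newcommand{\di}{\operatorname{dis}}
\newcommand{\Eis}{\operatorname{Eis}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\SL}{\operatorname{SL}}
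\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\Ad}{\operatorname{Ad}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\sprod}[2]{\langle#1,#2\rangle}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[Spectral asymptotics]
{Spectral asymptotics for arithmetic quotients of classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Weyl's law with remainder $O(t^{d-1}/\log t)$ for the spherical
cuspidal spectrum of congruence quotients of classical groups not of type
$A_1$. Here $d$ is the dimension of the symmetric space. The number field is
arbitrary and the group need not be quasi-split. For exceptional groups we
obtain the corresponding upper bound. In both cases the number of non-tempered
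cusp forms is $O(t^{d-2}/(\log t)^3)$. Already for $\GL(n)$ this sharpens
results of Lapid--M\"uller and Finis--Matz.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over $\Q$ and let $\A$ be the ring of
adeles. Cusp forms on $G(\Q)\bs G(\A)$ can rarely be constructed explicitly,
and a first question about them is how many there are. For forms which are
spherical at infinity, this is a question about the joint spectrum of the
invariant differential operators on a locally symmetric space. Let $d$ be its
dimension.

For compact quotients, Duistermaat--Kolk--Varadarajan \cite{DKV} counted the
spectrum in a domain dilated by $t$ with an error $O(t^{d-1})$. For the
Laplacian on a compact manifold of non-positive curvature, B\'erard
\cite{Ber} obtained $O(t^{d-1}/\log t)$. In the non-compact case the
continuous spectrum intervenes. Weyl's law for cusp forms is due to Selberg
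\cite{Sel} for $\SL(2)$, to Miller \cite{Mil} for $\SL(3,\Z)$, to M\"uller
\cite{Mu07} for $\SL(n)$, and to Lindenstrauss--Venkatesh \cite{LV} for split
adjoint groups.

Lapid and M\"uller \cite{LM} treated $\GL(n)$, at level $N\ge3$, with the
remainder $O(t^{d-1}(\log t)^{\max(n,3)})$, and bounded the non-tempered
spectrum by $O(t^{d-2})$. They expected such estimates to hold for every $G$.
The level restriction was removed, with a weaker remainder, by Matz--Templier
\cite{MT}. The best remainder known to us is that of Finis--Matz \cite{FM}. It
is $O(t^{d-1})$ for split classical groups and $G_2$ over $\Q$, with a loss in
types $A_1$ and $A_2$, and their bound for the non-tempered spectrum is again
$O(t^{d-2})$. These results depend on estimates for intertwining operators,
which Finis--Lapid \cite{FL17} proved for inner forms of $\GL(n)$, for $G_2$
and, using the endoscopic classification, for quasi-split classical groups.
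(See \cite{Mu23} for the Weyl law without remainder for these groups.) For
general Chevalley groups the remainder $O(t^{d-\delta})$, for some
$\delta>0$, was obtained in \cite{FL21}.

In this paper we go below $t^{d-1}$, and we do so for all forms of the
classical groups over all number fields, apart from type $A_1$.

To state the results, let $Z$ be the center of $G$ and $A_G$ the identity
component of the real points of its maximal $\Q$-split subtorus. Let
$K=K_\infty K_f$, where $K_\infty\subset G(\R)$ is maximal compact and
$K_f\subset G(\A_f)$ is open and compact. Put
\[
X=A_G\bs G(\R)/K_\infty,\qquad
Y=A_GG(\Q)\bs G(\A)/K=\bigsqcup_i\Gamma_i\bs X .
\]
We regard the $\Gamma_i$ as groups of isometries of $X$, and we assume the
following.
\begin{enumerate}
\item[(a)] The adjoint group of $G$ is $\Q$-simple, non-compact over $\R$ and
not of type $A_1$, and $Z(\R)/A_G$ is compact.
\item[(b)] No $\Gamma_i$ contains a reflection in a hypersurface.
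\end{enumerate}
Groups over number fields are included by restriction of scalars. Condition
(b) is automatic if $K_f$ is neat, and it holds for every $K_f$ unless $X$ is
a real hyperbolic space. We call $G$ \emph{classical} if it is of type $A$,
$B$, $C$ or $D$, the triality forms of $D_4$ being excluded.

Let $d=\dim X$, let $\vs$ be a Cartan subspace for $X$ and let $W$ be the Weyl
group. The Plancherel density $\beta$ on $\iii\vs^*$ is normalized in
\S\ref{prelim}. For a $W$-invariant set $B\subset\vs_\C^*$ let $m_{\cu}(B)$
(resp.~$m_{\di}(B)$) be the dimension of the space spanned by the cuspidal
(resp.~square-integrable) joint eigenfunctions on $Y$ with parameter in $B$.
Denote by $B_t(\mu)$ the ball of radius $t$ around $\mu$ in $\vs_\C^*$.
Finally, let $\Omega\subset\iii\vs^*$ be a bounded $W$-invariant Borel set such
that the $\epsilon$-neighborhood of $\partial\Omega$ has volume $O(\epsilon)$
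for $\epsilon\le1$. A piecewise $C^2$ boundary is more than enough.

\begin{theo}\label{mainthm}
Suppose that $G$ is classical. Then, as $t\to\infty$,
\[
m_{\cu}(t\Omega)=\frac{\vol(Y)}{\abs W}\int_{t\Omega}\beta(\lambda)\,d\lambda
+O\left(\frac{t^{d-1}}{\log t}\right).
\]
\end{theo}

\begin{theo}\label{genthm}
Let $G$ be classical or exceptional. Then, as $t\to\infty$,
\begin{gather}
m_{\cu}(t\Omega)\le\frac{\vol(Y)}{\abs W}\int_{t\Omega}\beta(\lambda)\,d\lambda
+O\left(\frac{t^{d-1}}{\log t}\right),\label{upper}\\
m_{\cu}(B_t(0)\setminus\iii\vs^*)=O\left(\frac{t^{d-2}}{(\log t)^3}\right).
\label{nontemp}
\end{gather}
For $G=\GL(n)$, $n\ge3$, the estimate \eqref{nontemp} also holds for $m_{\di}$.
\end{theo}

Thus both parts of \cite[Theorem 1.1]{LM} are improved for every $n\ge3$ and
every level. For $n=2$ the statement of Theorem \ref{mainthm} is false, since
Selberg's formula has a second term of order $t\log t$. Taking $\Omega$ to be a
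ball, we get the following.

\begin{corollary}\label{maincor}
Let $G$ be classical and let $N_{\cu}(t)$ be the number of cuspidal eigenvalues
$\le t^2$ of the Laplacian on $Y$. Then
\[
N_{\cu}(t)=\frac{\vol(Y)}{(4\pi)^{d/2}{\bf\Gamma}(d/2+1)}\,t^d
+O\left(\frac{t^{d-1}}{\log t}\right).
\]
In particular, this holds for $Y=\Gamma\bs\SL(n,\R)/\SO(n)$, where $n\ge3$ and
$\Gamma\subseteq\SL(n,\Z)$ is any congruence subgroup.
\end{corollary}

The proof follows the method of \cite{DKV} and \cite{LM}, with test functions
whose support grows like $\log t$, as in \cite{Ber}. In place of Arthur's trace
formula we integrate the automorphic kernel over a large compact part of $Y$.
(Compare \cite{Mil}, and the local upper bounds for the cuspidal spectrum in
\cite{BM23}.) The geometric side then requires only a lattice point count and
the decay of spherical functions proved by Blomer--Pohl \cite{BP} (see also
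\cite{MT}).

The main new point is on the spectral side. One has to bound the number of poles
of the intertwining operators close to the unitary axis. Previously this was
done through the functional equations of the relevant $L$-functions, and it is
asked in \cite{FL17} whether functoriality can be avoided. We pass to a larger
classical group. There, each such pole either produces a square-integrable
automorphic form with non-real Casimir eigenvalue, or is cancelled by a zero
far from the unitary axis. The first is impossible, and the zeros can be counted
by function theory. This argument has precedents. Residual Eisenstein series on
larger general linear groups were used by M{\oe}glin--Waldspurger
\cite[Appendice]{MW89} to locate the poles of Rankin--Selberg $L$-functions, and
Kim \cite{Kim} excluded poles by the unitarity of the residue. The combination
of the Maass--Selberg relation with function theory goes back to Selberg and to
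\cite{Mu89}.

Theorem \ref{mainthm} should hold for exceptional groups as well, but we do not
prove the lower bound for them. The only missing step is Proposition
\ref{winding}: the larger group which we need does not exist in general, for
instance for $E_8$. We also do not bound the residual spectrum, except for
$\GL(n)$.

The paper is organized as follows. In \S\ref{SL2} we explain the argument about
poles in the simplest example. Notation is set up in \S\ref{prelim}. In
\S\ref{method} we reduce the theorems to a geometric and a spectral estimate.
The former is proved in \S\ref{geom}. The latter is proved in \S\ref{spec},
using the results on intertwining operators of \S\ref{inter}.

\section{The $\SL(2)$ case}\label{SL2}

This section serves as motivation and is not used later. Let
$c(s)=\xi(s)/\xi(1+s)$ be the scattering coefficient of $\SL(2,\Z)$, where $\xi$
is the completed zeta function. We want to count the poles of $c$ near $\iii u$,
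for large $u$, without using the functional equation of $\xi$.

The poles are the mirror images of the zeros $z$ with $\Re z>0$. The
Maass--Selberg relation bounds $c$ to the right of the imaginary axis, and
Jensen's formula gives
\begin{equation}\label{jensen}
\sum_{\abs{z-\iii u}\le3,\ \Re z>0}\Re z=O(\log u).
\end{equation}
This says nothing about the number of zeros with very small real part.

Now consider the Borel Eisenstein series of $\SL(3)$ at
$\lambda=x\varpi_1+y\varpi_2$. The coefficients of its constant term are
\[
1,\quad c(x),\quad c(x)c(x+y),\quad c(y),\quad c(y)c(x+y),\quad
c(y)c(x+y)c(x).
\]
Since $c$ has a pole at $1$, the last three survive in the residue at $y=1$.
Suppose that $c(x+1)c(x)$ has a non-real pole $x_0$ with $\Re x_0>-\frac12$. The
other two surviving terms are regular there. Hence the leading Laurent
coefficient at $x_0$ has the single exponent $w_l\lambda$, where $w_l$ is the
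longest Weyl element and
$\lambda=\frac{2x_0+1}3\alpha_1+\frac{x_0+2}3\alpha_2$. It is therefore
square-integrable. Up to real constants its Casimir eigenvalue is $x_0^2+x_0$,
which is not real. This is a contradiction.

Consequently, every pole $x_0$ of $c$ near $\iii u$ forces a zero at $x_0+1$.
By \eqref{jensen} there are $O(\log u)$ of these.

\section{Preliminaries}\label{prelim}

Implied constants may depend on $G$, $K$ and $\Omega$. The letter $C$ denotes
such a constant, not always the same. In bounds involving an exponent $-N$, the
number $N$ is arbitrary and the implied constant may depend on it.

\subsection{}
Let $r=\dim\vs$ and let $\rho$ be as usual. Let $o\in X$ be the base point, put
$\abs x=\dist(o,x)$, and let $\phi_\lambda$ be the spherical function. For
$h\in C_c^\infty(\vs)$ put $\hat h(\lambda)=\int h(H)e^{\sprod\lambda H}\,dH$.
We say that $F$ is of \emph{type $R$} if $F=\hat h$ with $h$ invariant under $W$
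and supported in the ball of radius $R$. By the Paley--Wiener theorem
\cite[Ch.~IV]{Hel} the function
\begin{equation}\label{inv}
k_F(x)=\frac1{\abs W}\int_{\iii\vs^*}F(\lambda)\phi_{-\lambda}(x)
\beta(\lambda)\,d\lambda
\end{equation}
is then supported in $\abs x\le R$. Let $k_F(x,y)$ be the associated invariant
kernel. We normalize $\beta$ so that this kernel, integrated against the
Riemannian measure, acts by $F(\lambda)$ on eigenfunctions with parameter
$\lambda$.

Let $\Phi$ be the set of indivisible positive roots of $\vs$. For
$\alpha\in\Phi$ put $\lambda_\alpha=\sprod\lambda\alpha/\norm\alpha$ and let
$d_\alpha$ be the sum of the multiplicities of $\alpha$ and $2\alpha$. Then
$\sum d_\alpha=d-r$. The Gindikin--Karpelevich formula gives, on $\iii\vs^*$,
\begin{equation}\label{planch}
\beta(\lambda)\asymp\prod_{\alpha\in\Phi}\abs{\lambda_\alpha}^2
(1+\abs{\lambda_\alpha})^{d_\alpha-2}
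\le\tilde\beta(\lambda):=\prod_{\alpha\in\Phi}(1+\abs{\lambda_\alpha})^{d_\alpha}.
\end{equation}
Let $\norm\lambda_*$ be the least norm of a component of $\lambda$ with respect
to the decomposition of $X$ into irreducible factors, and put
$\beta^*(\lambda)=\tilde\beta(\lambda)(1+\norm\lambda_*)^{-1/4}$. As $G$ is not
of type $A_1$, each irreducible factor of $X$ accounts for at least two of the
$d-r$ factors of $\tilde\beta$. Hence, for every $\alpha\in\Phi$,
\begin{equation}\label{betastar}
\beta(\lambda)\norm\lambda_*^{-1/4}\ll\beta^*(\lambda)
\ll(1+\abs{\lambda_\alpha})(1+\norm\lambda)^{d-r-5/4}.
\end{equation}

\subsection{}
Let $P_0=M_0N_0$ be a minimal parabolic $\Q$-subgroup, with modulus function
$\delta_0$ and simple roots $\Delta_0$. Let $A_0$ be the identity component of
the real points of the maximal $\Q$-split torus of $M_0\cap G^{\rm der}$. We may
assume that its Lie algebra $\vs_0$ lies in $\vs$, and that $K_\infty$ is the
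Archimedean factor of a maximal compact subgroup $\K$ of $G(\A)$ in good
position with respect to $M_0$.

A Siegel set is a set
\[
\Sg=\{pa\cdot o:\ p\in\omega,\ a\in A_0,\ a^\alpha\ge c\text{ for all }
\alpha\in\Delta_0\},
\]
where $\omega\subset P_0(\R)$ is compact and $c>0$. For such $p$ and $a$ the
element $a^{-1}pa$ stays bounded, and $\vol(\omega a\cdot o)\ll\delta_0(a)^{-1}$.
We use two facts from reduction theory \cite{Bor}. First, $Y$ is covered by the
images of one Siegel set $\Sg$ under finitely many maps
$X\to\Gamma\bs X\subseteq Y$, where each $\Gamma$ is a rational conjugate of some
$\Gamma_i$. Second, a Siegel set meets only finitely many of its
$\Gamma$-translates.

For $T\ge1$ let $Y_T\subseteq Y$ be the union of the images of the part of $\Sg$
where $a^\alpha\le e^T$ for all $\alpha\in\Delta_0$. Then
\begin{equation}\label{volT}
\vol(Y\setminus Y_T)\ll e^{-T}.
\end{equation}

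\begin{lemma}\label{cuspmass}
If $\varphi$ is a cusp form on $Y$ with parameter $\lambda$, then
\[
\int_{Y\setminus Y_T}\abs\varphi^2\ll e^{-2T}(1+\norm\lambda)^2\norm\varphi^2.
\]
\end{lemma}

\begin{proof}
Let $\alpha\in\Delta_0$ and let $U$ be the unipotent radical of the corresponding
maximal parabolic subgroup. Let $\omega_U\subset U(\R)$ be a compact set which
covers the nilmanifold $(\Gamma\cap U)\bs U(\R)$. Suppose that $x=pa\cdot o$ lies
in a Siegel set and $a^\alpha>e^T$. The differential of $n\mapsto nx$ is
$O(e^{-T})$ on $\omega_U$, and $n\mapsto\varphi(nx)$ has mean zero on the
nilmanifold. By the Poincar\'e inequality,
\[
\int_{\omega_U}\abs{\varphi(nx)}^2\,dn\ll
e^{-2T}\int_{\omega_U}\abs{\nabla\varphi(nx)}^2\,dn.
\]
Integrate over such $x$ in $\omega_U^{-1}\Sg$ and sum over $\alpha$. Siegel sets
map to $Y$ with bounded multiplicity, and
$\norm{\nabla\varphi}\ll(1+\norm\lambda)\norm\varphi$. The lemma follows.
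\end{proof}

\subsection{}
Let $P=MN_P$ be a parabolic $\Q$-subgroup with $M\supseteq M_0$. We take $\vs_M$
modulo $\vs_G$ throughout. Let $\pi$ occur discretely in
$L^2(A_MM(\Q)\bs M(\A))$, and let $\AF_\pi(P)$ be the space induced from its
isotypic component. For $\varphi\in\AF_\pi(P)$ let $E(\varphi,\lambda)$ be the
Eisenstein series. If $\pi_\infty$ is spherical, let $\lambda_\pi\in\vs_\C^*$ be
its parameter. It vanishes on $\vs_M$.

Define a positive $W$-invariant measure $m_T$ on $\vs_\C^*$ by requiring that,
for $W$-invariant $F$,
\begin{equation}\label{defm}
\int F\,dm_T=\sum_{P\supseteq P_0}\kappa_P\sum_\pi\int_{\iii\vs_M^*}
F(\lambda_\pi+\lambda)\sum_\varphi\int_{Y_T}\abs{E(x,\varphi,\lambda)}^2\,dx\,
d\lambda.
\end{equation}
Here $\varphi$ runs over an orthonormal basis of the $K$-fixed vectors of the
induced representation, and the $\kappa_P>0$ are the constants in Langlands'
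spectral decomposition of $L^2(Y)$. The spectral expansion of the automorphic
kernel converges absolutely \cite[\S4]{Art78}. For $F$ of type $R$ it gives
\begin{equation}\label{pretrace}
\int F\,dm_T=\sum_i\int_{Y_T\cap\,\Gamma_i\bs X}\ \sum_{\gamma\in\Gamma_i}
k_F(x,\gamma x)\,dx.
\end{equation}
By unitarity, every $\lambda$ in the support of $m_T$ satisfies
\begin{equation}\label{unitary}
\norm{\Re\lambda}\le\norm\rho,\qquad-\bar\lambda\in W\lambda.
\end{equation}
By Wallach's theorem \cite{Wal84}, a square-integrable automorphic
representation which is tempered at infinity is cuspidal. Therefore
\begin{equation}\label{split}
m_T=m_{T,\cu}+m_{T,\Eis}\quad\text{on }\iii\vs^*.
\end{equation}
Here $m_{T,\cu}$ is the contribution of the cusp forms on $Y$, and $m_{T,\Eis}$
is that of the terms with $P\ne G$, $\pi$ cuspidal and
$\lambda_\pi\in\iii\vs^*$.

\section{The method of Duistermaat--Kolk--Varadarajan}\label{method}

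From now on $t$ is large and
\[
T=2\log t,\qquad L=\epsilon_0\log t.
\]
The constant $\epsilon_0>0$ is so small that each factor $T^Ce^{CL}$ occurring
below is $O(t^{1/100})$. The next two propositions are proved in \S\ref{geom}
and \S\ref{spec}.

\begin{prop}\label{maingeom}
If $F$ is of type $R>0$, then
\[
\int F\,dm_T=\frac{\vol(Y_T)}{\abs W}\int_{\iii\vs^*}F\beta\,d\lambda
+O\left(T^rR^{7/4}e^{CR}\int_{\iii\vs^*}\abs F\beta^*\,d\lambda\right).
\]
\end{prop}

\begin{prop}\label{mainspec}
If $G$ is classical, then $m_{T,\Eis}(t\Omega)=O(t^{d-1}/\log t)$.
\end{prop}

The following three statements use only Proposition \ref{maingeom}. We begin
with a local bound; for the choice of test function compare \cite{BM20}.

\begin{lemma}\label{local}
Let $b=1+\norm\rho$. For $\mu\in\iii\vs^*$ and $R\ge1$ we have
\[
m_T(B_{b/R}(\mu))\ll R^{-r}\bigl(\tilde\beta(\mu)+T^re^{CR}\beta^*(\mu)\bigr).
\]
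\end{lemma}

\begin{proof}
Choose a radial $g\in C_c^\infty(\vs)$, supported in a ball of small radius
$\epsilon$, with $g\ge0$, $\hat g(0)=1$ and $\hat g\ge0$ on $\iii\vs^*$. Put
\[
F_1(\lambda)=\sum_{w\in W}\hat g(R(w\lambda-\mu)),\qquad
F(\lambda)=F_1(\lambda)\overline{F_1(-\bar\lambda)}.
\]
Then $F$ is of type $R$, and $F=\abs{F_1}^2$ on the support of $m_T$ by
\eqref{unitary}. Let $\lambda\in B_{b/R}(\mu)$. Each term of $F_1(\lambda)$ is
within $e^{\epsilon b}-1$ of a non-negative number, and the term $w=1$ is that
close to $1$. Hence $\abs{F_1(\lambda)}\ge\frac12$ if $\epsilon$ is small. Now
apply Proposition \ref{maingeom} and the rapid decay of $\hat g$.
\end{proof}

Taking $R=L$ and using \eqref{betastar} we get
\begin{equation}\label{smallball}
m_T(B_{1/L}(\mu))\ll L^{-r}(t+\norm\mu)^{d-r}.
\end{equation}
Taking $R=1$ we get
\begin{equation}\label{unitball}
m_T(\{\lambda:\norm{\iii\Im\lambda-\mu}\le1\})\ll T^r\tilde\beta(\mu).
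\end{equation}
A neighborhood of the walls in a ball of radius $u\ge1$ is covered by
$O(u^{r-1})$ unit balls, on which $\tilde\beta\ll u^{d-r-1}$. Thus
\begin{equation}\label{walls}
m_T\bigl(\{\lambda\in B_u(0):\min_{\alpha\in\Phi}\abs{\Im\lambda_\alpha}\le1\}
\bigr)\ll T^ru^{d-2}.
\end{equation}
By \eqref{unitary}, if $\lambda\notin\iii\vs^*$ is in the support of $m_T$, then
$\Im\lambda$ lies on a wall. So \eqref{walls} applies to the non-tempered
spectrum.

\begin{prop}\label{total}
We have
$m_T(t\Omega)=\dfrac{\vol(Y)}{\abs W}\displaystyle\int_{t\Omega}\beta\,d\lambda
+O(t^{d-1}/L)$.
\end{prop}

\begin{proof}
Let $g$ be smooth, radial and supported in the unit ball, with
$\int_{\iii\vs^*}\hat g=1$. The function
\[
F_R(\lambda)=R^r\int_{t\Omega}\hat g(R(\lambda-\mu))\,d\mu
\]
is of type $R$. On $\iii\vs^*$ we have
\[
\abs{F_R-{\bf1}_{t\Omega}}\ll\psi_R,\qquad
\psi_R(\lambda):=(1+R\dist(\lambda,t\partial\Omega))^{-N}.
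\]
Let $R\ge1/t$ and $k\ge1$. By the assumption on $\Omega$, the $k/R$-neighborhood
of $t\partial\Omega$ has volume $O(k^rt^{r-1}/R)$, and $\norm\lambda\ll kt$ on
it. Therefore
\begin{equation}\label{shell}
\int_{\iii\vs^*}\psi_R(\lambda)(t+\norm\lambda)^\kappa\,d\lambda
\ll t^{\kappa+r-1}/R,\qquad0\le\kappa\le d.
\end{equation}

Choose $R_0\in[1/t,2/t)$ of the form $2^{-j}L$ and write
\[
F_L=F_{R_0}+\sum_{R=2R_0,4R_0,\dots,L}(F_R-F_{R/2}).
\]
The term with index $R$, including $R=R_0$, is of type $R$ and is $O(\psi_R)$ on
$\iii\vs^*$. We apply Proposition \ref{maingeom} to each term. By
\eqref{betastar} and \eqref{shell} the errors add up to
\[
O\Bigl(\sum_RT^rR^{3/4}e^{CR}t^{d-5/4}\Bigr)=O(t^{d-6/5}).
\]
Using \eqref{shell} again, together with \eqref{volT}, we obtain
\[
\int F_L\,dm_T=\frac{\vol(Y)}{\abs W}\int_{t\Omega}\beta\,d\lambda+O(t^{d-1}/L).
\]

It remains to compare the left-hand side with $m_T(t\Omega)$. On the support of
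$m_T$ we have $F_L(\lambda)\ll e^{CL}(1+\norm\lambda/t)^{-N}$. By \eqref{walls},
the complement of $\iii\vs^*$ contributes $O(t^{d-3/2})$. On $\iii\vs^*$, the
function $\psi_L$ varies by a bounded factor on balls of radius $1/L$. So
\eqref{smallball} and \eqref{shell} give
$\int_{\iii\vs^*}\psi_L\,dm_T\ll t^{d-1}/L$.
\end{proof}

\begin{prop}\label{compl}
We have $m_T(B_t(0)\setminus\iii\vs^*)\ll t^{d-2}/L^3$.
\end{prop}

\begin{proof}
If $r=1$, the left-hand side is $O(T)$ by \eqref{unitball}, which suffices. Let
$r\ge2$. For $\alpha\in\Phi$ let $\lambda^\alpha$ be the component of $\lambda$
orthogonal to $\alpha$. Choose radial test functions $g_1$ on $\R$ and $g_2$ on
$\R^{r-1}$ as in the proof of Lemma \ref{local}. Then $\hat g_1\ge1$ on $\R$,
and we may assume that $\hat g_2\ge\frac12$ on the imaginary unit ball. The
function
\[
F(\lambda)=\sum_{\alpha\in\Phi}\hat g_1(L\lambda_\alpha)\,
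\hat g_2(\lambda^\alpha/t)
\]
is of type $L$ and is non-negative on $\iii\vs^*$. By \eqref{planch} we have
$\beta(\lambda)\ll\abs{\lambda_\alpha}^2(1+\norm\lambda)^{d-r-1}$. Together with
\eqref{betastar} and Proposition \ref{maingeom} this gives
\begin{equation}\label{wallint}
\int F\,dm_T\ll t^{d-2}L^{-3}+T^re^{CL}t^{d-9/4}\ll t^{d-2}L^{-3}.
\end{equation}

Let $\mathcal E$ be the set of $\lambda$ such that
$\abs{\Im\lambda_\alpha}\le t^{1/10}$ for two different $\alpha\in\Phi$. By
\eqref{unitball}, $m_T(\mathcal E\cap B_u(0))\ll T^rt^{2/5}u^{d-4}$ for $u\ge t$.
Also $F(\lambda)\ll e^{CL}(1+\norm\lambda/t)^{-N}$ on the support of $m_T$. Hence
$\mathcal E$ contributes $O(t^{d-3})$, both to \eqref{wallint} and to the
quantity to be estimated.

Now let $\lambda\notin\iii\vs^*\cup\mathcal E$ be in the support, and choose $w$
with $w\lambda=-\bar\lambda$. Then $w\ne1$ fixes $\Im\lambda$, which lies on only
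one wall. So $w$ is the reflection in some $\alpha\in\Phi$. It follows that
$\lambda_\alpha$ is real and $\lambda^\alpha$ is imaginary. The term of
$F(\lambda)$ indexed by $\alpha$ is therefore non-negative, and it is at least
$\frac12$ if $\norm\lambda\le t$. The other terms are
$O(t^{-N}(1+\norm\lambda/t)^{-N})$ because $\lambda\notin\mathcal E$. The
proposition now follows from \eqref{wallint}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{mainthm} and \ref{genthm}]
By Lemma \ref{cuspmass}, $m_{T,\cu}(B)=(1+O(t^{-2}))m_{\cu}(B)$ for
$W$-invariant $B\subseteq B_{Ct}(0)$. Since $m_{T,\cu}\le m_T$, Propositions
\ref{total} and \ref{compl} give \eqref{upper} and \eqref{nontemp}. Theorem
\ref{mainthm} follows from \eqref{split} and Propositions \ref{mainspec} and
\ref{total}.

Let $G=\GL(n)$. By \cite{MW89}, a residual representation $\pi$ occurs with
multiplicity one, and it is the Langlands quotient attached to a cuspidal
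representation $\tau$ of $\GL(n')$, where $n'$ is a proper divisor of $n$. If
$\pi^K\ne0$ and $\norm{\lambda_\pi}\le t$, then $\tau$ is spherical at infinity,
of bounded level and with parameter $O(t)$, and $\dim\pi^K=O(1)$. Donnelly's
bound \cite{Don} states that a locally symmetric space of finite volume and
dimension $d'$ carries $O(t^{d'})$ cusp forms with eigenvalue $\le t^2$. Here
$d'=n'(n'+1)/2-1\le d-3$, so the residual spectrum is negligible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
The Laplace eigenvalue is $\norm\rho^2-\sprod\lambda\lambda$. By
\eqref{nontemp} it is enough to count the $\lambda\in\iii\vs^*$ of norm at most
$(t^2-\norm\rho^2)^{1/2}=t+O(1/t)$. By Stirling's formula, the factor of $\beta$
belonging to $\alpha$ is a constant multiple of
$\abs{\lambda_\alpha}^{d_\alpha}+O((1+\abs{\lambda_\alpha})^{d_\alpha-2})$. Hence
the integral of $\beta$ over this ball is a constant times $t^d$, up to
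$O(t^{d-2}\log t)$. The constant is identified in \cite[\S8]{DKV}.
\end{proof}

\section{The geometric side}\label{geom}

In this section we prove Proposition \ref{maingeom}. Blomer and Pohl
\cite[Theorem 2]{BP} show that
$\phi_\lambda(x)\ll\prod_j(1+\norm{\lambda_j}\abs{x_j})^{-1/2}$ for
$\lambda\in\iii\vs^*$ and bounded $x$, where $j$ runs over the irreducible
factors of $X$. In particular,
\begin{equation}\label{BP}
\phi_\lambda(x)\ll(1+\norm\lambda_*\abs x)^{-1/2},\qquad\abs x\le2.
\end{equation}
At the cost of the exponent we can remove the restriction on $x$.

\begin{lemma}\label{sph}
For $\lambda\in\iii\vs^*$ and $x\in X$ we have
$\phi_\lambda(x)\ll(\norm\lambda_*\min(1,\abs x))^{-1/4}$.
\end{lemma}

\begin{proof}
We may assume that $\abs x\ge1$. The orbit of $x$ under the identity component of
$K_\infty$ is connected and has circumradius $\abs x$. For every $n$ it therefore
contains points $x_1,\dots,x_n$ with $\dist(x,x_j)=j/n$. Then
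$\abs{j-k}/n\le\dist(x_j,x_k)\le2$. Let $v$ be a spherical unit vector in the
unitary representation with parameter $\lambda$, and put $v_j=g_jv$, where
$x_j=g_j\cdot o$. Since $(v_j,v)=\phi_\lambda(x)$ for all $j$, \eqref{BP} gives
\[
\abs{\phi_\lambda(x)}^2\le\Bigl\lVert\frac1n\sum_jv_j\Bigr\rVert^2
\ll\frac1{n^2}\sum_{j,k}\bigl(1+\norm\lambda_*\abs{j-k}/n\bigr)^{-1/2}.
\]
As $n\to\infty$ the right-hand side has a limit which is
$O(\norm\lambda_*^{-1/2})$.
\end{proof}

For $x\in\Gamma\bs X\subseteq Y$ let $n(x,u)$ be the number of $\gamma\ne1$ in
$\Gamma$ with $\dist(x,\gamma x)\le u$.

\begin{lemma}\label{count}
For all $u>0$ we have $\int_{Y_T}n(x,u)\,dx\ll T^ru^2e^{Cu}$.
\end{lemma}

\begin{proof}
After enlarging $\omega$, we can cover $Y_T$ by the images of $O(T^r)$ sets
$\omega a\cdot o$, with $a$ as in the definition of $\Sg$. Each of them has volume
$O(1)$. A ball of radius $u\ge1$ is covered by $O(e^{Cu})$ balls of radius
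$\frac12$, so $n(x,u)\ll e^{Cu}(1+n(x,1))$. It is thus enough to show that
\begin{equation}\label{piece}
\int_{\omega a\cdot o}n(x,u)\,dx\ll u^2,\qquad0<u\le1.
\end{equation}

In the products below, $\alpha$ runs over the roots of $A_0$ in $N_0$, repeated
with multiplicity. Let $\theta$ be the highest root, so that
$1\ll a^\alpha\ll a^\theta$. (If $G$ is anisotropic, put $a^\theta=1$.) We claim
that
\begin{equation}\label{theta}
\prod_\alpha(a^{-\alpha}+u)\ll(a^{-\theta}+u)^2,\qquad0\le u\le1.
\end{equation}
This is trivial if $G$ is anisotropic. Otherwise, note that all factors are
bounded. If $\theta$ is simple, its multiplicity is $\dim N_0$, which is at least
$2$ by (a). If not, its root space is spanned by brackets. The product then has
two further factors, belonging to roots $\alpha,\alpha'$ with sum $\theta$, and
$(a^{-\alpha}+u)(a^{-\alpha'}+u)\ll a^{-\theta}+u$. This proves \eqref{theta}.

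Next we show that for $x\in\omega a\cdot o$ and $u\le1$,
\begin{equation}\label{pointcount}
1+n(x,u)\ll\prod_\alpha(1+ua^\alpha).
\end{equation}
The unit ball around $x$ lies in $(\Gamma\cap N_0)\Sg'$ for a fixed Siegel set
$\Sg'$. Hence the $\gamma$ to be counted lie in a fixed finite set of cosets
$(\Gamma\cap N_0)\xi$. If $\gamma$ and $\gamma'$ lie in the same coset, then
$\nu=\gamma'\gamma^{-1}\in\Gamma\cap N_0$ moves $x$ by at most $2u$. Since
$a^{-1}\omega a$ is bounded, this implies $\norm{\Ad(a^{-1})\log\nu}\ll u$.
Moreover, $\log\nu$ belongs to a fixed direct sum of lattices in the root spaces.
This proves \eqref{pointcount}.

In particular, there is a fixed integer $k$ such that $1+n(x,u)\le k$ for
$u\le\min(1,a^{-\theta})$. Put $\iota=\min(1,a^{-\theta})/k$. If
$\dist(x,\gamma x)\le\iota$, then two of $1,\gamma,\dots,\gamma^k$ coincide, so
$\gamma$ has order at most $k$.

Suppose that $u>\iota/3$. By \eqref{pointcount} and \eqref{theta}, the integral
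in \eqref{piece} is
\[
\ll\delta_0(a)^{-1}\prod_\alpha(1+ua^\alpha)=\prod_\alpha(a^{-\alpha}+u)\ll u^2.
\]

Suppose that $u\le\iota/3$. Let $\{x_j\}$ be a maximal $\iota/3$-separated subset
of $\omega a\cdot o$. Since $\iota\le a^{-\theta}$, the disjoint balls of radius
$\iota/6$ around the $x_j$ lie in $\omega'a\cdot o$ for a fixed compact $\omega'$.
So there are $O(\iota^{-d}\delta_0(a)^{-1})$ points $x_j$. Let
$\dist(x,x_j)\le\iota/3$ and $\dist(x,\gamma x)\le u$, with $\gamma\ne1$. Then
$\gamma$ moves $x_j$ by at most $\iota$. Hence for given $j$ there are at most $k$
possibilities for $\gamma$, each of order at most $k$. The circumcenter of the
$\gamma$-orbit of $x$ is fixed by $\gamma$ and is within $ku$ of $x$. By (b), the
fixed set of $\gamma$ is totally geodesic of codimension at least $2$. For given
$j$ and $\gamma$, these $x$ therefore form a set of volume $O(u^2\iota^{d-2})$. The
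integral in \eqref{piece} is thus $O(u^2a^{2\theta}\delta_0(a)^{-1})$, which is
$O(u^2)$ by the case $u=0$ of \eqref{theta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{maingeom}]
In \eqref{pretrace} the terms $\gamma=1$ give the main term. By \eqref{inv},
\eqref{betastar} and Lemma \ref{sph},
\[
k_F(x)\ll\min(1,\abs x)^{-1/4}\int_{\iii\vs^*}\abs F\beta^*\,d\lambda.
\]
Group the remaining terms according to $u/2<\dist(x,\gamma x)\le u$, where
$u=R,R/2,\dots$. (The fixed points form a null set.) Now apply Lemma \ref{count}
and note that $\sum_uu^2e^{Cu}\min(1,u)^{-1/4}\ll R^{7/4}e^{(C+1)R}$.
\end{proof}

\section{Intertwining operators}\label{inter}

\subsection{}
In this section $G$ is any connected reductive $\Q$-group, unless stated
otherwise. We take $K=\prod_vK_v$ to be an open normal subgroup of $\K$
containing $K_\infty$. Let $S\ni\infty$ be a fixed, sufficiently large finite set
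of places, outside which $K_v$ is hyperspecial. Let $\pars(M)$ be the set of
parabolic subgroups with Levi component $M$, and let $\Sigma_P$ be the set of
reduced roots of $P\in\pars(M)$. Denote by $\Pi(M,t)$ the set of cuspidal
representations $\pi$ of $A_M\bs M(\A)$ for which the induced representation
$I_P(\pi)$ has a non-zero $K$-fixed vector and $\norm{\lambda_\pi}\le t$.

We use the intertwining operators $M_{Q|P}(\lambda)$ of \cite[\S1]{Art82}. The
space induced from the cuspidal $\pi$-isotypic component is a multiple of
$I_P(\pi)$, and $M_{Q|P}(\lambda)$ acts in the same way on each copy. Suppose that
$P$ and $Q$ are adjacent along $\alpha\in\Sigma_P$. Then the operator depends only
on $s=\sprod\lambda{\alpha^\vee}$, and we write it as
$M_\alpha(\pi,s):I_P(\pi)\to I_Q(\pi)$. It is unitary on $\iii\R$, and its poles
in $\Re s>0$ are real and simple \cite[IV.3.11]{MW95}. On vectors which are
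unramified outside $S$,
\begin{equation}\label{factor}
M_\alpha(\pi,s)=c_\alpha(\pi,s)\bigotimes_{v\in S}J_v(s),
\end{equation}
where the $J_v$ are the unnormalized local intertwining operators. Up to a
constant factor and a rescaling of $s$, Langlands' formula \cite{Lan} reads
\begin{equation}\label{GK}
c_\alpha(\pi,s)=\prod_j\frac{L^S(js,\pi,r_j)}{L^S(1+js,\pi,r_j)}.
\end{equation}
Here $\oplus r_j$ is the adjoint representation of ${}^LM$ on the dual nilpotent
algebra attached to $\alpha$.

Throughout this section $\eta>0$ is sufficiently small in terms of the fixed
data, and $I\subset[-t,t]$ is an interval of length at most $1$ whose distance
from $0$ is at least $\eta$. We write $\norm\cdot_K$ for the operator norm on
$K$-fixed vectors.

\begin{prop}\label{winding}
Let $G$ be classical and $\pi\in\Pi(M,t)$. Then
\[
\int_I\norm{M_\alpha'(\pi,\iii u)}_K\,du\ll\eta^{-5}\log t.
\]
\end{prop}

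The proof takes up the rest of the section. Let $D(s)$ be the determinant of
$M_\alpha(\pi,s)$ on the $K$-fixed vectors, with respect to orthonormal bases.

\begin{lemma}\label{locop}
The following hold uniformly for $\pi\in\Pi(M,t)$.
\begin{enumerate}
\item $\dim I_P(\pi)^K=O(1)$.
\item For $v\in S$ the operators $J_v(s)^{\pm1}$, on the space of all
$\K_v$-finite vectors, have $O(1)$ poles in any unit disc, counted with their
orders.
\item There is a constant $\sigma_0\ge1$ such that $\abs{D(s)}\ge t^{-C}$ for
$\Re s=\sigma_0$ and $\abs{\Im s}\le2t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v\in S$ be finite. Since $\pi_v$ has bounded level, it embeds in a
representation induced from $\sigma\otimes\chi$, where $\sigma$ belongs to a fixed
finite set of supercuspidal representations of Levi subgroups and $\chi$ is
unramified. Since $\pi_v$ is unitary, $\chi$ lies in a fixed compact set
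\cite{Tad}. This gives (1). Similarly, $\pi_\infty$ embeds in a spherical
principal series whose parameter has bounded real part.

In either case $J_v(s)$ is the restriction of a product of boundedly many rank
one operators. Each is evaluated at $z=z_0+\kappa s$, with $\kappa>0$ fixed and
$\Re z_0$ bounded. For finite $v$ these operators and their inverses form finitely
many rational families in a fixed power of $q_v^{-z}$ \cite[IV.1, IV.3]{Wald}. For
$v=\infty$ their poles, and those of their inverses, have bounded order and lie in
a fixed arithmetic progression \cite{KS}. This gives (2).

For (3) take $\sigma_0$ large. The Satake parameters of $\pi$ are bounded by those
of the trivial representation, so $\abs{c_\alpha(\pi,s)}\gg1$ by \eqref{GK}. On the
spherical vector $J_\infty(s)$ is a product of rank one Harish-Chandra
$c$-functions, which is at least $t^{-C}$ in absolute value by Stirling's formula.
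Let $v\in S$ be finite. In the compact picture, $J_v(s)^*$ is the operator in the
opposite direction at $-\bar s$. So $J_v(s)^*J_v(s)$ is the restriction of the
analogous product for $\sigma\otimes\chi$. On $K_v$-fixed vectors the rank one
factors are generically invertible rational matrices. They are therefore regular
and invertible when $\abs{\Re z}$ is large. By compactness, the eigenvalues of
$J_v(s)^*J_v(s)$ on these vectors are bounded away from $0$ for $\Re s=\sigma_0$.
\end{proof}

\begin{lemma}\label{fntheory}
Let $\pi\in\Pi(M,t)$ and fix $C_0>0$. Count zeros and poles with multiplicity.
\begin{enumerate}
\item $c_\alpha(\pi,s)$ has $O(\eta^{-3}\log t)$ zeros with
$\eta\le\Re s\le C_0$ and $\Im s\in I$.
\item If $c_\alpha(\pi,s)$ has $p$ poles within distance $\eta/2$ of $\iii I$, then
\[
\int_I\norm{M_\alpha'(\pi,\iii u)}_K\,du\ll p+\eta^{-5}\log t.
\]
\end{enumerate}
\end{lemma}

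\begin{proof}
Let $s=\sigma+\iii u$ with $\sigma>0$ and $u\ne0$. The operator $M_\alpha(\pi,s)$
is induced from a Levi subgroup in which $M$ is maximal. For a unit vector
$\varphi$ in the induced representation of that group, the Maass--Selberg
relation \cite[IV.2.3]{MW95} and the positivity of the norm give
\[
\frac{1-y^2}{2\sigma}+\frac y{\abs u}\ge0,\qquad
y=e^{-C\sigma}\norm{M_\alpha(\pi,s)\varphi},
\]
with $C$ independent of $\pi$. Hence
$\norm{M_\alpha(\pi,s)}\le e^{C\sigma}(1+2\sigma/\abs u)$.

We treat the case $I\subset[\eta,\infty)$; the other is symmetric. Put
$a=\inf I-3\eta/4$ and consider the half-strip $\Re s\ge0$, $a\le\Im s\le a+\pi$.
For a suitable $b=O(1/\eta)$, the operator $A(s)=e^{-bs}M_\alpha(\pi,s)$ on
$I_P(\pi)^K$ is holomorphic and contractive there, and it is unitary for
$\Re s=0$. It follows that $-A(\iii u)^{-1}A'(\iii u)$ is Hermitian and
non-negative. Its norm is at most its trace, so
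$\norm{A'(\iii u)}\le\abs{f'(\iii u)}$ for $f=\det A$.

The map $z=\cosh(s-\iii a)$ takes the half-strip to the upper half-plane, and its
vertical side to $[-1,1]$. Regard $f$ as a function of $z$, with zeros $z_j$. Since
$\abs f\le1$, the canonical factorization gives
\begin{equation}\label{canon}
-\log\abs{f}=\sum_j\log\left|\frac{z-\bar z_j}{z-z_j}\right|+\kappa\Im z
+\int_\R\frac{\Im z}{\abs{z-y}^2}\,d\nu(y)
\end{equation}
with $\kappa\ge0$ and $\nu\ge0$. The measure $\nu$ vanishes on $(-1,1)$, where $f$
is continuous of modulus $1$. Evaluating at $z=\iii\sinh\sigma_0$ and using Lemma
\ref{locop}, we get
\begin{equation}\label{mass}
\sum_j\frac{\Im z_j}{1+\abs{z_j}^2}+\kappa+\int\frac{d\nu(y)}{1+y^2}
\ll\eta^{-1}\log t.
\end{equation}
In the region of part (1) we have $\abs z\ll1$ and $\Im z\gg\eta^2$. So $D$ has
$O(\eta^{-3}\log t)$ zeros there. By \eqref{factor} and Lemma \ref{locop}, the
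same is true of $c_\alpha$.

Taking the normal derivative of \eqref{canon} at $x\in(-1,1)$ gives
\[
\left|\frac{df}{dz}(x)\right|=\sum_j\frac{2\Im z_j}{\abs{x-z_j}^2}+\kappa
+\int\frac{d\nu(y)}{(x-y)^2}.
\]
We integrate this over the image of $\iii I$. If $z$ is the image of a point of the
closed half-strip at distance at least $\eta/2$ from $\iii I$, then
$\abs{x-z}\gg\eta^2(1+\abs z)$. By \eqref{mass}, the zeros of this kind, together
with $\kappa$ and $\nu$, contribute $O(\eta^{-5}\log t)$. Every other zero
contributes at most $2\pi$. Since $D(-\bar s)\overline{D(s)}=1$, these other zeros
reflect to poles of $D$ within $\eta/2$ of $\iii I$. By \eqref{factor} and Lemma
\ref{locop} there are $O(p+1)$ of them. This proves (2).
\end{proof}

\subsection{}
We now carry out the argument of \S\ref{SL2} in general.

\begin{lemma}\label{double}
Suppose that the adjoint group of $G$ is $\Q$-simple and that $P$ has exactly two
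simple roots $\alpha$ and $\alpha'$. Fix $C_0>1$. Let $\pi\in\Pi(M,t)$ be such
that $c_{\alpha'}(\pi,\cdot)$ has a pole at some $y_0\in[C_0^{-1},C_0]$. Then
$c_\alpha(\pi,\cdot)$ has $O(\eta^{-3}\log t)$ poles within distance $\eta/2$ of
$\iii I$.
\end{lemma}

\begin{proof}
We may assume that $P$ is standard. Write $\lambda=x\varpi+y\varpi'$, where
$\varpi,\varpi'$ is the basis dual to $\alpha^\vee,\alpha'^\vee$. For the other
roots $\gamma\in\Sigma_P$ we have
$\sprod\lambda{\gamma^\vee}=p_\gamma x+q_\gamma y$ with $p_\gamma,q_\gamma>0$.
Since the relative root system is irreducible, $\varpi'$ is a combination of
$\alpha$ and $\alpha'$ with strictly positive coefficients. Let $\mathcal U$ be
the set of $x$ within $\eta/2$ of $\iii I$. For $x\in\mathcal U$ and small $\eta$
we therefore have:
\begin{enumerate}
\item[(i)] $\Re(x\varpi+y_0\varpi')$ is a combination of $\alpha$ and $\alpha'$
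with strictly positive coefficients;
\item[(ii)] $\Re(p_\gamma x+q_\gamma y_0)\asymp1$ and
$\abs{\Im(p_\gamma x+q_\gamma y_0)}\gg\eta$.
\end{enumerate}

A local intertwining operator does not vanish identically at any point, as one
sees from sections supported in the open cell. Hence $M_{\alpha'}(\pi,y)$ has a
pole at $y_0$, necessarily simple. Choose a $\K$-finite $\varphi\in I_P(\pi)$,
unramified outside $S$, such that the residue $\psi$ of
$M_{\alpha'}(\pi,y)\varphi$ is non-zero.

The cuspidal components of $E(\varphi,\lambda)$ are sums of terms
$M(w,\lambda)\varphi$ with exponent $w\lambda$ \cite[II.1.7]{MW95}. A meromorphic
family of automorphic forms has the same singularities as its cuspidal components
\cite[I.4.10]{MW95}. Thus
\[
\mathcal E(x)=\bigl[(y-y_0)E(\varphi,\lambda)\bigr]_{y=y_0}
\]
is a meromorphic family of automorphic forms. Up to a translation and an
exponential factor, $M(w,\lambda)$ is the product of the rank one operators for
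the roots of $\Sigma_P$ which $w$ makes negative. If $w\alpha'>0$, the term does
not contribute to $\mathcal E$. If $w\alpha'<0$ and $w\alpha>0$, its contribution
is holomorphic on $\mathcal U$, by (ii). There remains only the longest element
$w_l$, which corresponds to $M_{\overline P|P}(\lambda)$.

Suppose that its contribution has a pole at $x_0\in\mathcal U$, and put
$\lambda_0=x_0\varpi+y_0\varpi'$. The leading Laurent coefficient of $\mathcal E$
at $x_0$ is then a non-zero automorphic form whose only cuspidal exponent is
$w_l\lambda_0$. By (i), $\Re w_l\lambda_0$ is a combination of the simple roots
with strictly negative coefficients. By Langlands' criterion
\cite[I.4.11]{MW95} the form is square-integrable, so its Casimir eigenvalue is
real. This eigenvalue differs from $\sprod{\lambda_0}{\lambda_0}$ by a real
constant. However,
\[
\Im\sprod{\lambda_0}{\lambda_0}=2\,\Im x_0\,\sprod\varpi{\Re\lambda_0}\ne0
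\]
by (i). This is a contradiction.

We conclude from \eqref{factor} that
\[
c_\alpha(\pi,x)\prod_{\gamma\ne\alpha,\alpha'}
c_\gamma(\pi,p_\gamma x+q_\gamma y_0)\cdot J(x)\psi
\]
is holomorphic on $\mathcal U$, where $J(x)$ is a product of local operators at
the places of $S$. Apply $J(x)^{-1}$. By Lemma \ref{locop}(2), the scalar factor
has $O(1)$ poles in $\mathcal U$. By (ii) and Lemma \ref{fntheory}(1), the factors
$c_\gamma$ have $O(\eta^{-3}\log t)$ zeros there. The lemma follows.
\end{proof}

\subsection{}
It remains to reach the situation of Lemma \ref{double}. This is the only place
where we use that $G$ is classical.

\begin{lemma}\label{enlarge}
Let $G$ be classical and fix $M$ and $\alpha$. There exist $G'$, $P'=M'N_{P'}$,
$K'$ and $C_0$ as in Lemma \ref{double}, with the following property. For every
$\pi\in\Pi(M,t)$ there is $\pi'\in\Pi(M',Ct)$ such that
\begin{enumerate}
\item $c_\alpha(\pi',\cdot)=c_\alpha(\pi,\cdot)$, up to a fixed constant factor and
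a fixed positive rescaling of the variable;
\item $c_{\alpha'}(\pi',\cdot)$ has a pole in $[C_0^{-1},C_0]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We enlarge $S$ when necessary, always independently of $\pi$.

\emph{Step 1: restriction.} The root subgroups for the multiples of $\alpha$
generate an almost $\Q$-simple group. Let $H$ be its simply connected cover, and
let $M_H$ be the preimage of $M$, a maximal Levi subgroup of $H$. The $r_j$ in
\eqref{GK} factor through ${}^LM_H$. So $c_\alpha(\pi,\cdot)$ depends only on the
images in ${}^LM_H$ of the Satake parameters of $\pi$.

Let $\varphi\ne0$ be a cusp form in $\pi$ fixed by $K\cap M(\A)$. By the finiteness
of the class number of $M$, we have $\varphi(x)\ne0$ for some $x$ whose finite part
belongs to a fixed finite set. The function $h\mapsto\varphi(hx)$ on
$A_{M_H}M_H(\Q)\bs M_H(\A)$ is non-zero, bounded and cuspidal. It is invariant
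under a maximal compact subgroup of $M_H(\R)$ and under a fixed open subgroup of
$M_H(\A_f)$. It is also an eigenfunction of the spherical Hecke algebras at
$\infty$ and outside $S$, with the parameters induced by those of $\pi$. Hence
there is a cuspidal representation $\sigma$ of $M_H(\A)$ with the same invariance
and the same parameters.

\emph{Step 2: extension.} The group $H$ is again classical. By the classification
of these groups \cite[\S26]{KMRT}, it is the derived group of a group $G(V)$ of the
following kind. There is a division algebra $\mathcal D$ over a number field and a
$\mathcal D$-vector space $V$, either without a form or with a non-degenerate
$\pm$-Hermitian form. In the first case $G(V)=\GL(V)$. In the second, $G(V)$ is the
isometry group if the form is of unitary or symplectic type, and $\GSpin(V)$ if it
is of orthogonal type. All these are viewed as groups over $\Q$.

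A maximal parabolic subgroup is the stabilizer of a subspace, totally isotropic in
the second case. Thus $M_H=\tilde M\cap H$, where
\[
\tilde M=\GL(k,\mathcal D)\times G(V_0)
\]
for some $k\ge1$ and a smaller space $V_0$. For $\GSpin$ we embed
$\GL(k,\mathcal D)$ by the lift from $\SO(V)$ on which the spinor norm is the
reduced norm. This lift exists and is unique over the algebraic closure, so it is
rational. By convention $\GSpin(0)=\GL(1)$.

The subgroup $M_H$ contains the derived group of $\tilde M$. By a theorem of
Labesse--Schwermer \cite[Theorem 1.1.1]{LS}, in this situation every cuspidal
representation of $M_H(\A)$ occurs in the restriction of a cuspidal representation
of $\tilde M(\A)$. Let $\tilde\pi$ be such a representation for $\sigma$.

We control its ramification by twisting. Let $\mathcal T$ be the torus
$\tilde M/M_H=G(V)/H$. Fix a compact subgroup $\tilde K\subset\tilde M(\A)$ which is
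maximal at $\infty$ and open at the finite places. We take it so small that
$\tilde K\cap M_H(\A)$ has a non-zero fixed vector in every $\sigma$ from Step 1,
and that the image $K_{\mathcal T}$ of $\tilde K$ in $\mathcal T(\A)$ meets
$\mathcal T(\Q)$ trivially. The compact abelian group $K_{\mathcal T}$ acts on the
$\tilde K\cap M_H(\A)$-fixed vectors of $\tilde\pi$, so it has an eigenvector there.
The eigencharacter extends to a unitary character of
$\mathcal T(\Q)\bs\mathcal T(\A)$. After twisting by its inverse, $\tilde\pi$ has a
$\tilde K$-fixed vector. The Archimedean parameters of the unitary characters of
$\mathcal T(\Q)\bs\mathcal T(\A)/K_{\mathcal T}$ form a cocompact group. By a
further twist we can therefore arrange that $\tilde\pi$ is trivial on
$A_{\tilde M}$ and that $\norm{\lambda_{\tilde\pi}}\ll t$. None of this changes the
images of the Satake parameters in ${}^LM_H$.

\emph{Step 3: doubling the linear block.} Write $\tilde\pi=\tau\otimes\pi_0$. Let
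$V'=V\oplus\mathcal D^k$ in the first case. In the second, let $V'$ be the
orthogonal sum of $V$ and $k$ hyperbolic planes. Put
\[
G'=G(V'),\qquad M'=\GL(k,\mathcal D)\times\GL(k,\mathcal D)\times G(V_0),\qquad
\pi'=\tau\otimes\tau\otimes\pi_0.
\]
The adjoint group of $G'$ is $\Q$-simple, and $\pi'\in\Pi(M',Ct)$ for a suitable
fixed $K'$. The standard parabolic subgroup with Levi component $M'$ has two simple
roots $\alpha$ and $\alpha'$. They belong to the Levi subgroups
$\GL(k,\mathcal D)\times G(V)$ and $\GL(2k,\mathcal D)\times G(V_0)$, respectively.
Property (1) follows from \eqref{GK}.

Up to the same normalizations, $c_{\alpha'}(\pi',s)=\mathcal L(s)/\mathcal L(s+1)$
with $\mathcal L(s)=L^S(s,\tau\times\tau^\vee)$. This identity continues
$\mathcal L$ meromorphically to $\C$. Let $F$ be the center of $\mathcal D$ and
$n=k\deg\mathcal D$. By Cauchy's identity, the Euler factor of $\mathcal L$ at a
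place $v$ of $F$ is $\sum_\nu\abs{s_\nu(\tau_v)}^2q_v^{-\abs\nu s}$, where
$s_\nu(\tau_v)$ is the Schur polynomial of the Satake parameter. The partitions
$\nu=(j,\dots,j)$ of length $n$ have coefficient $1$, since the central character
is unitary. Thus $\mathcal L(s)$ has non-negative coefficients and dominates
$\zeta_F^S(ns)$. Together with the trivial bound for the Satake parameters, this
shows that its abscissa of convergence $s_0$ lies in $[1/n,n]$. By Landau's lemma
$s_0$ is a pole of $\mathcal L$, whereas $\mathcal L(s_0+1)$ is finite. This
proves (2).
\end{proof}

By Lemmas \ref{double} and \ref{enlarge} we have $p\ll\eta^{-3}\log t$ in Lemma
\ref{fntheory}(2). This proves Proposition \ref{winding}.

\section{The spectral side}\label{spec}

We return to the setting of \S\ref{method} and prove Proposition \ref{mainspec}.
Fix a proper standard parabolic subgroup $P=MN_P$, and put $l=\dim\vs_M$ and
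$\eta=1/L$. We have to estimate the part of \eqref{defm} for which $\pi$ is
cuspidal and $\mu=\lambda_\pi+\lambda\in B_{Ct}(0)\cap\iii\vs^*$. Call
$(\pi,\lambda)$ \emph{regular} if
\[
\abs{\mu_\alpha}>1\ \text{ for all }\alpha\in\Phi,\qquad
\abs{\sprod\lambda{\alpha^\vee}}\ge\eta\ \text{ for all }\alpha\in\Sigma_P.
\]
The pairs violating the first condition contribute $O(T^rt^{d-2})$, by
\eqref{walls}. Note that $\sprod\lambda{\alpha^\vee}=\sprod\mu{\alpha^\vee}$ for
$\alpha\in\Sigma_P$. So if the second condition fails, $\mu$ is within $O(1/L)$ of
one of finitely many hyperplanes. Such $\mu$ are covered by $O((tL)^{r-1})$ balls
of radius $1/L$, and they contribute $O(t^{d-1}/L)$ by \eqref{smallball}.

It remains to treat the regular pairs. The sum over $\varphi$ in \eqref{defm} can
only increase if $K$ is made smaller, so we may take $K$ as in \S\ref{inter}. Put
\[
\Delta_\alpha(\pi,\lambda)=T+\max\norm{M_\alpha'(\pi,\sprod\lambda{\alpha^\vee})}_K,
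\]
where the maximum is over the pairs in $\pars(M)$ adjacent along the reduced root
$\alpha$.

\begin{lemma}\label{MS}
If $(\pi,\lambda)$ is regular and $\varphi\in\AF_\pi(P)^K$ is a unit vector, then
\[
\int_{Y_T}\abs{E(x,\varphi,\lambda)}^2\,dx\ll
\sum_{\alpha_1,\dots,\alpha_l}\ \prod_{j=1}^l\Delta_{\alpha_j}(\pi,\lambda),
\]
where the sum is over the bases of $\vs_M^*$ consisting of reduced roots.
\end{lemma}

\begin{proof}
Let $\Lambda^\TT$ be Arthur's truncation operator. The points above $Y_T$ have
representatives of logarithmic height $O(T)$. By \cite[\S5]{Art78} we can therefore
choose $\TT\in\vs_0$ of norm $O(T)$, deep in the positive chamber, such that
$\Lambda^{\TT+U}$ does not change the values of a function above $Y_T$, for all $U$
in a fixed ball. Thus our integral is
$O(\norm{\Lambda^{\TT+U}E(\varphi,\lambda)}^2)$ for each such $U$.

Let $\nu\in\iii\vs_M^*$ be small and in general position. As $\pi$ is cuspidal,
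Langlands' formula \cite[\S4]{Art80} expresses the inner product of
$\Lambda^\TT E(\varphi,\lambda+\nu)$ and $\Lambda^\TT E(\varphi,\lambda)$ exactly as
\begin{equation}\label{inner}
\sum_{P'\supseteq P_0}\ \sum_{w,w'\in W(\vs_P,\vs_{P'})}
\frac{e^{\sprod{\xi}\TT}}{\theta_{P'}(\xi)}
\bigl(M(w',\lambda+\nu)\varphi,M(w,\lambda)\varphi\bigr),\qquad
\xi=w'(\lambda+\nu)-w\lambda.
\end{equation}
Here $\theta_{P'}(\xi)$ is a constant multiple of the product of the
$\sprod\xi{\alpha^\vee}$ over the simple roots of $P'$.

We first remove the terms with $w\ne w'$. Such a term vanishes unless
$w_1=w^{-1}w'$ fixes $\pi$. In that case $w_1$ is induced by an element
$\tilde w\ne1$ of $W$ which fixes $\lambda_\pi$. By regularity,
$\norm{w_1\lambda-\lambda}=\norm{\tilde w\mu-\mu}>2$, so that $\norm\xi\ge1$. Let
$U_\xi\in\vs_0$ be the shortest positive multiple of $\Im\xi$ with
$e^{\sprod\xi{U_\xi}}=-1$. Let $\kappa_\nu$ be the convolution, over all these
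terms, of the uniform probability measures on $\{0,U_\xi\}$. It is supported in a
fixed ball, and it annihilates each of the functions $e^{\sprod\xi\cdot}$. So if we
replace $\TT$ by $\TT+U$ in \eqref{inner} and average over $U$ with respect to
$\kappa_\nu$, only the terms $w=w'$ remain.

By \cite[\S2]{Art82}, the sum of those terms is
\begin{equation}\label{GM}
\sum_{Q\in\pars(M)}\frac{(A_Q(\nu)\varphi,\varphi)}{\theta_Q(\nu)},\qquad
A_Q(\nu)=e^{\sprod\nu{Z_Q}}M_{Q|P}(\lambda)^{-1}M_{Q|P}(\lambda+\nu).
\end{equation}
The points $Z_Q\in\vs_M$ are affine functions of $\TT+U$, and
$Z_Q-Z_{Q'}\in\R\alpha^\vee$ when $Q$ and $Q'$ are adjacent along $\alpha$. The sum
extends to a smooth function of $(\nu,U)$. Letting $\nu\to0$, we see that it
suffices to bound \eqref{GM} at $\nu=0$, uniformly for bounded $U$.

We have $A_Q(0)=1$. For $Q$ and $Q'$ adjacent along $\alpha$, the operator
\[
A_Q(\nu)A_{Q'}(\nu)^{-1}=e^{\sprod\nu{Z_Q-Z_{Q'}}}
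M_{Q|P}(\lambda)^{-1}M_{Q|Q'}(\lambda+\nu)M_{Q'|P}(\lambda)
\]
depends only on $\sprod\nu{\alpha^\vee}$. Let $A_{Q,Q'}$ be its derivative at $0$ in
this variable. By unitarity, $\norm{A_{Q,Q'}}_K\ll\Delta_\alpha(\pi,\lambda)$. The
two properties just noted say that $(A_Q)$ is a compatible family in the sense of
Finis--Lapid. For any such family, the value of $\sum_QA_Q/\theta_Q$ at $0$ is a
universal linear combination of products $A_{Q_1,Q_1'}\cdots A_{Q_l,Q_l'}$ whose $l$
roots form a basis of $\vs_M^*$. This is the identity of \cite{FL11} which underlies
\cite[Theorem 4]{FLM}. The lemma follows.
\end{proof}

For each basis in Lemma \ref{MS} we use the $\sprod\lambda{\alpha_j^\vee}$ as
coordinates. Each of them ranges over $O(t)$ intervals of length at most $1$, at
distance at least $\eta$ from $0$. By Proposition \ref{winding}, with $Ct$ in place
of $t$, the integral of $\prod_j\Delta_{\alpha_j}(\pi,\lambda)$ over the regular
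$\lambda$ is $O(t^l(\log t)^{6l})$, uniformly in $\pi$.

The space $\AF_\pi(P)^K$ embeds in the sum of $[\K:K]$ copies of the space of
$\pi$-isotypic cusp forms on $M$ which are fixed by $K\cap M(\A)$. The corresponding
locally symmetric space has dimension $d-\dim N_P-l$. Up to a finite cover, each of
its components is the product of a flat torus and a space of non-compact type.
Hence Donnelly's bound \cite{Don} gives
\[
\sum_\pi\dim\AF_\pi(P)^K\ll t^{d-\dim N_P-l},
\]
the sum being over the $\pi$ under consideration. Since $G$ is not of type $A_1$, we
have $\dim N_P\ge2$. The regular pairs therefore contribute
$O(t^{d-2}(\log t)^{6r})$. This proves Proposition \ref{mainspec}, and with it
Theorem \ref{mainthm}.

\end{document}
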